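\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\Conf{\operatorname{Conf}}

\title{\bf Vertex Trajectories of Flexible Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study how the vertices of an embedded flexible polyhedron in $\R^3$ can move. We show that self-intersections can always be removed: the small flexes of any closed orientable polyhedron with distinct vertices are reproduced exactly by an embedded polyhedron of the same genus. We use this to prove two versions of Kempe's theorem for embedded polyhedral spheres. Every algebraic motion of finitely many distinct points is locally performed by vertices of such a sphere, and every nonempty compact connected semialgebraic subset of $\R^3$ is exactly the set traced by one vertex.
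\end{abstract}

\section{Introduction}

A polyhedron is flexible if it can change its shape while each of its faces stays rigid. Convex polyhedra are not flexible by Cauchy's theorem, and neither are generic triangulated spheres \cite{Gluck}. Bricard \cite{Bricard} classified the flexible octahedra, all of which intersect themselves. Eighty years later, Connelly \cite{Con77} found an embedded flexible sphere. He removed the two singular points of an immersed example by inserting a piece of a Bricard octahedron, called a \emph{crinkle}. Flexes obey strong restrictions, since they preserve the enclosed volume \cite{Sabitov} and the Dehn invariant \cite{GI}. We refer to \cite{Gai} for a survey.\\

The situation for bar linkages is very different. Kempe \cite{Kempe} showed how to draw a piece of any plane algebraic curve with a linkage. Complete proofs and extensions are due to Kapovich and Millson \cite{KM} and to King \cite{King}, and Abel et al.\ \cite{Abel} showed that the bars need not cross. The result closest to ours is that of Miranda \cite{Miranda}, who proved Kempe's theorem for embedded polyhedral linkages in dimension three and higher. These are complexes of rigid faces, and they are not required to be spheres.\\

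In this paper we ask whether Kempe's theorem holds for the classical objects of the theory, namely embedded polyhedral spheres. There are two obstacles. First, a mechanism computes by means of closed kinematic loops, and thickening a loop creates a handle. Second, the known ways of producing flexible spheres also produce self-intersections. Crinkles remove them in particular cases, where the parameters are found by experiment (see Atlason and Guest \cite{AG}), but we know of no general method in the literature. We overcome both obstacles with line-symmetric Bricard octahedra.\\

In Section~\ref{sec:networks} we pass from polyhedra to \emph{hinge networks}, which retain the hinges and forget the shapes of the faces. We show that any hinge can be replaced by an octahedron with one edge removed (Lemma~\ref{lem:bridge}). In Section~\ref{sec:embedding} we use such replacements to untangle the graph of hinges until it lies on an embedded surface (Proposition~\ref{prop:untangle}). We then make the pieces of this surface rigid with Sch\"onhardt's twisted prism (Lemma~\ref{lem:lock}). Section~\ref{sec:tracing} deals with the handles. We show that two hinges anywhere on a sphere can be coupled without changing the topology (Proposition~\ref{prop:link}), and that such couplings express all polynomial equations. Our main results are the following. Here $\Conf(P)$ denotes the space of polyhedra with the same triangulation and edge lengths as $P$, with one face held fixed.

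\begin{theorem*}[Theorem~\ref{thm:embed}]
Let $P$ be a closed orientable polyhedron, possibly self-intersecting, whose vertices are distinct. There is an embedded polyhedron $P'$ of the same genus, whose vertices include those of $P$, such that forgetting the new vertices is a homeomorphism between neighborhoods of $P'$ in $\Conf(P')$ and of $P$ in $\Conf(P)$.
\end{theorem*}

\begin{theorem*}[Theorem~\ref{thm:kempe}]
Let $X\subset\R^3$ be a nonempty compact connected semialgebraic set. There is an embedded polyhedral sphere with a fixed face, which stays embedded under all continuous flexes, and a vertex whose set of positions under these flexes is exactly $X$.
\end{theorem*}

\noindent Theorem~\ref{thm:local} prescribes, locally, the simultaneous motion of any number of vertices.

\section{Polyhedra and hinge networks}\label{sec:networks}

\subsection{Hinge networks and their motions}

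Let $S$ be a closed connected oriented surface. A \emph{polyhedron} $P$ is a triangulation of $S$ together with a map $S\to\R^3$ that is affine and injective on each triangle. It is \emph{embedded} if this map is injective, which is an open condition. We fix one face. The \emph{configuration space} $\Conf(P)$ consists of the placements of the vertices that have the same edge lengths as $P$ and agree with $P$ on the fixed face. It is a compact real algebraic set.

A \emph{hinge network} $N$ consists of a finite graph drawn on $S$ without crossings, a base point $o\in S$ off the graph, and an injective placement of the vertices in $\R^3$. The graph may be disconnected and may have multiple edges, but it has no loops or isolated vertices. Faces and cyclic orders always refer to the drawing on $S$. The \emph{line} of an edge is the line in $\R^3$ through its two ends.

Assign an angle $\alpha_e$ to each edge $e$. For an end $v$ of $e$, let $R_{v,e}$ be the rotation by $\alpha_e$ about the line of $e$, directed from $v$ to the other end. Given a path on $S$ transverse to the graph, we multiply, from left to right, one rotation $R_{v,e}$ for each crossing, where $v$ is the end of $e$ on the left of the path. We call $\alpha$ a \emph{motion} if this product is the identity for every closed path. A small loop around a vertex $v$ gives the \emph{vertex equation}
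\begin{equation}\label{eq:vertex}
R_{v,e_1}R_{v,e_2}\cdots R_{v,e_r}=\mathrm{id},
\end{equation}
which is the usual closure condition of rigid origami \cite{BH}. If $S$ is a sphere, the vertex equations imply all the others. The \emph{position} of $v$ under a motion is $g(v)$, where $g$ is the product along any path from $o$ to a point next to $v$. We only consider small angles, and we write $\M(N)$ for the germ at $0$ of the set of motions.

\begin{example}\label{ex:polyhedron}
The edges of a polyhedron $P$ with distinct vertices form a network, with $o$ in the fixed face. In a nearby point of $\Conf(P)$, each face $F$ is displaced by a rigid motion $g_F$. For adjacent faces, $g_F^{-1}g_{F'}$ is a rotation about their common edge. This identifies the germ of $\Conf(P)$ at $P$ with the motions of the network. Up to sign, $\alpha_e$ is the change of the dihedral angle at $e$.
\end{example}

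\begin{example}\label{ex:flow}
Suppose that several edges have the same line, and choose a direction on that line. The \emph{flow} along an oriented edge is $\alpha_e$ or $-\alpha_e$, according to whether the edge points in the chosen direction or not. If all edges at a vertex have this line, then \eqref{eq:vertex} says that flow is conserved there. Hence an isolated edge has angle $0$. A \emph{bigon}, i.e.\ two vertices joined by two edges, has one free angle. A \emph{theta graph}, i.e.\ two vertices joined by three edges, has three flows with sum $0$.
\end{example}

We say that a network $N'$ on $S$ \emph{refines} $N$ if its vertices include those of $N$ and there is a homeomorphism $\M(N')\to\M(N)$ with two properties:
\begin{itemize}
\item[(R1)] It preserves the positions of the vertices of $N$.
\item[(R2)] For each edge $e$ of $N$, the angle of some edge of $N'$ is a continuous strictly monotone function of $\alpha_e$.
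\end{itemize}
This relation is transitive. By Example~\ref{ex:flow}, subdividing an edge is a refinement. The new vertex may be placed at any unused point of the line of the edge, also outside the segment.

\subsection{Bricard bridges}

Let $\sigma$ be a half-turn of $\R^3$. Given three points $u,v,w$, put $u'=\sigma u$, $v'=\sigma v$ and $w'=\sigma w$. Let $O$ be the octahedron whose pairs of opposite vertices are $\{u,u'\}$, $\{v,v'\}$ and $\{w,w'\}$. We call $O$ \emph{nondegenerate} if, at each vertex, any three of the four edges are linearly independent. Bricard \cite{Bricard} discovered that line-symmetric octahedra flex. We need the following precise form.

\begin{lemma}\label{lem:octahedron}
Let $O$ be nondegenerate. Then $\M(O)$ is a smooth curve $\tau\mapsto\alpha(\tau)$ on which each of the twelve angles is a coordinate. Every small solution of a single vertex equation of $O$ is the restriction of $\alpha(\tau)$ for a unique $\tau$.
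\end{lemma}

\begin{proof}
The linearization of \eqref{eq:vertex} is $\sum_i\dot\alpha_{e_i}n_i=0$, where $n_i$ is the unit vector along $e_i$. By the implicit function theorem, each vertex equation defines a smooth curve on which each of its four angles is a coordinate. Since the graph is connected, one angle determines all the others, both for the equations and for their linearization. It remains to find a curve of motions with nonzero velocity.

Fix $\sigma$, and consider the map $\R^9\to\R^6$ that sends $(u,v,w)$ to the squared lengths of the six pairs of symmetric edges. A vector in the kernel of its differential is an infinitesimal flex of $O$, so it gives a solution $\dot\alpha$ of the linearized equations. These solutions form a space of dimension at most $1$. If $\dot\alpha=0$, the flex is an infinitesimal rigid motion commuting with $\sigma$, and these form a space of dimension $2$. The kernel therefore has dimension exactly $3$, and the map is a submersion. Its fiber is smooth and contains a curve with $\dot\alpha\neq0$.
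\end{proof}

A \emph{bridge} over $uv$ is the graph of $O$ with the edge $uv$ removed. Its \emph{spine} is the path $u,v',u',v$. The bridge is the $1$-skeleton of a disk, formed by the six triangles that join $w$ and $w'$ to the spine. To \emph{bridge} an edge $uv$ of a network means to replace it by a bridge, drawn on $S$ in a thin disk along that edge.

\begin{lemma}\label{lem:bridge}
Bridging an edge with a nondegenerate octahedron is a refinement, provided that the four new vertices are placed at unused points.
\end{lemma}

\begin{proof}
The vertices $u',v',w,w'$ span a connected subgraph that meets all eleven edges. By Lemma~\ref{lem:octahedron}, their equations hold if and only if the eleven angles are those of $\alpha(\tau)$ for some $\tau$. Let $\theta$ be the angle of the removed edge in $\alpha(\tau)$. By the vertex equations of $O$, the three edges of the bridge at $u$ multiply to the rotation by $-\theta$ about the line from $u$ to $v$, and similarly at $v$. Thus crossing the bridge has the same effect as crossing an edge $uv$ with angle $-\theta$. Since $\theta$ and each of the eleven angles are coordinates on the curve, the claim follows.
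\end{proof}

\begin{lemma}\label{lem:generic}
Fix $u\neq v$ and finitely many segments in $\R^3$. For a dense set of pairs $(\sigma,w)$, the octahedron is nondegenerate, the bridge is an embedded graph, and it meets the given segments at most in $u$ and $v$.
\end{lemma}

\begin{proof}
The pairs form a connected analytic manifold, so it suffices to see that each unwanted incidence fails for some pair. Take $\sigma$ about the vertical axis and write the vertices as $(\pm a_i,z_i)$ with $a_i\in\R^2$. Four of them are coplanar only if $(z_i-z_j)\det(a_i,a_j)=0$ or
\[
(z_k-z_i)\det(a_i,a_j)=\pm(z_j-z_i)\det(a_i,a_k)
\]
for distinct indices. This fails for general $a_i,z_i$, and a similarity moves two adjacent vertices to $u$ and $v$. This gives the first two assertions. For the last one, note that the line of a new edge at $u$ or $v$ can be made any line through that point, and the line of any other new edge can be made any line in $\R^3$.
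\end{proof}

\section{Removal of self-intersections}\label{sec:embedding}

In this section we prove that every network is refined by an embedded polyhedron. All topological objects are piecewise linear. A network is \emph{embedded} if its edges, taken as segments, form an embedded graph in $\R^3$. An embedding in $\R^3$ of a graph drawn on $S$ is \emph{spanned} if it extends to an embedding of $S$. This property is invariant under ambient isotopy.

A \emph{construction} is a finite sequence of subdivisions and bridgings, in which degenerate octahedra are allowed. Suppose that a construction ends with an embedded spanned network. By Lemma~\ref{lem:generic}, we can perturb its bridges one after another to make them nondegenerate, moving each later subdivision point with its edge. The result is still embedded and spanned, and by Lemma~\ref{lem:bridge} it is a refinement. We may therefore work with degenerate bridges. We begin with a standard fact about bands.

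\begin{lemma}\label{lem:band}
Let $\Gamma\subset\R^3$ be a spanned graph. Let $K\subset\R^3$ be an embedded disk that meets $\Gamma$ exactly in an edge $e$, which is a properly embedded arc in $K$. Replace $e$ by a graph drawn in $K$ and containing $e$, and make the same replacement in the drawing on $S$. Then the new graph is spanned.
\end{lemma}

\begin{proof}
Let $\Sigma\supset\Gamma$ be the embedded surface. Take a regular neighborhood $B$ of $e$ pinched at its two ends, meeting $\Gamma$ only in $e$. It is the suspension of a disk, with axis $e$, and $\Sigma\cap B$ is the suspension of a diameter. The disk $K$ has a pinched neighborhood of the same form, in which $K$ is the suspension of a shorter segment through the center. As $K$ collapses to $e$, the uniqueness of relative regular neighborhoods \cite{Cohen} lets us assume that this neighborhood is $B$ too. An orientation-preserving homeomorphism of $B$ that fixes $e$ is isotopic to the identity through such homeomorphisms; twists unwind at the pinched ends. Hence we can move $K$ into $\Sigma$ while keeping $\Gamma$ fixed. A half-turn of $B$ about $e$ exchanges the two halves of $K$, so we can match the drawing on $S$.
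\end{proof}

The next lemma is Connelly's crinkle \cite{Con77}, stated for networks.

\begin{lemma}\label{lem:crinkle}
Suppose that the segments of a network meet only at common ends and at finitely many points where exactly two of them cross. Resolve each crossing by pushing one edge slightly to a chosen side of the plane of the two edges. If the resulting graph is spanned, then some construction turns the network into an embedded spanned one.
\end{lemma}

\begin{proof}
We work in a small ball around a crossing of $e$ and $f$. After a similarity, $e$ lies on the $y$-axis, $f$ lies in the plane $x=0$, they cross at $(0,\frac12,0)$, and $e$ is to be pushed into $x<0$. Subdivide $e$ at $u=(0,-1,0)$ and $v=(0,1,0)$. Bridge $uv$ using $\sigma(x,y,z)=(y,x,-z)$ and $w=(-1,-1,\eta)$, with $\eta>0$ small. Then
\[
u'=(-1,0,0),\qquad v'=(1,0,0),\qquad w'=(-1,-1,-\eta).
\]
The spine is a simple arc in the plane $z=0$, which $f$ meets only at the crossing. Replacing $uv$ by the spine gives the chosen resolution, up to isotopy.

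The six triangles form an embedded disk $K$ that meets $z=0$ exactly in the spine. Four of them lie in $y\leq0$, and the other two lie in $\{x<0\}\cup\{v\}$. Moreover, $K$ lies in the slab $|z|\leq\eta$, in which $f$ satisfies $x=0$ and $0<y<1$. Hence $K$ misses $f$, and Lemma~\ref{lem:band} applies.
\end{proof}

A crinkle only separates edges that already meet. To reach distant edges we use a second shape of bridge. Let $\Pi$ be a parallelogram with consecutive vertices $u,v,u',v'$. Let $\sigma$ be the half-turn about the normal through its center, and place $w$ halfway between the center and the midpoint of $uv$. We call this bridge the \emph{arch} in $\Pi$. Its \emph{window} is the triangle $uvw$, and its \emph{body} is the closure of the rest of $\Pi$.

The arch lies in its body and has exactly two crossings, namely $wu'$ with $w'v$, and $wv'$ with $w'u$. Pushing $w$ and $w'$ slightly to opposite sides of $\Pi$ resolves both, and turns the six triangles into an embedded disk close to the body. We call it the \emph{disk of the arch}.

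\begin{lemma}\label{lem:change}
Let $N$ be an embedded network with a regular projection to a plane. Suppose that some choice of over- and under-crossings in this diagram gives a spanned graph. Then some construction turns $N$ into an embedded spanned network.
\end{lemma}

\begin{proof}
Consider a crossing that has to be changed, where a point $x$ of an edge $e$ lies below a point $y$ of an edge $f$. Subdivide $e$ at two nearby points $u,v$ with midpoint $x$. Insert the arch in a vertical parallelogram over $uv$, tall enough for $y$ to lie inside the window. If $uv$ is short, the body meets the other edges only in $u$ and $v$, and the arches at different crossings are disjoint. The spine passes above $f$. Thus, keeping only the spines, we get the spanned graph of the hypothesis. By Lemma~\ref{lem:band}, it stays spanned when we add the $1$-skeleta of the disks of the arches. This is a resolution of the crossings of the arches, so Lemma~\ref{lem:crinkle} finishes the proof.
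\end{proof}

Crossing changes alone do not suffice, since an edge may pass on the wrong side of a vertex in the diagram. Arches correct this as well.

\begin{proposition}\label{prop:untangle}
Every network has an embedded spanned refinement.
\end{proposition}

\begin{proof}
Bridging all edges as in Lemma~\ref{lem:generic}, we may assume that the network is embedded. Choose any embedding of $S$ in $\R^3$, and a diagram $D$ of the spanned graph that it contains. After subdividing, each edge of $D$ passes through at most one crossing, and only once. Choose a generic projection $\pi:\R^3\to\R^2$, and call the images of the vertices of the network \emph{punctures}. Applying an orientation-preserving homeomorphism of the plane to $D$, we may assume that its vertices are the corresponding punctures. Let $\gamma_e$ be the arc of $D$ that represents $e$.

\emph{Step 1: the homotopy classes.} Let $e=uv$, and let $\ell$ be the projection of its line. We replace $e$ by a chain in which short segments of its line alternate with arches based on that line. The chain begins and ends with short segments at $u$ and $v$. We claim that this can be done so that
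\begin{itemize}
\item[(a)] the projected bodies and inner segments contain no puncture, and
\item[(b)] the path formed by the projected segments and spines is homotopic to $\gamma_e$, through paths whose interiors avoid the punctures.
\end{itemize}
We use two kinds of arches. A very low arch, on either side of $\ell$, has no puncture in its body, although its base may contain punctures. Chains of low arches represent every homotopy class of paths in a thin strip around $\ell$. Next, choose a general point $c\in\ell$. For a puncture $z\notin\ell$, take a long thin parallelogram with a short base centered at $c$, directed towards $z$. We can arrange that $z$ lies inside its window and that it contains no other puncture. Its spine goes once around $z$, in either direction as we wish. The line $\ell$ and the segments from $c$ to these punctures form a tree containing all punctures. Hence these loops, together with the loops in the strip, generate the fundamental group of the punctured plane. This proves the claim.

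Do this for all edges, keeping the short segments disjoint except at common vertices. Perturb the arches by Lemma~\ref{lem:generic} to get an embedded network $N_1$. Then perturb $\pi$, and with it $D$, to make the projection of $N_1$ regular. Properties (a) and (b) persist.

\emph{Step 2: the crossings.} By Lemma~\ref{lem:change}, it suffices to find a spanned graph with the same projection as $N_1$. We first lift the graph $\Gamma$ formed by the segments and spines. Choose disjoint height intervals $I_e\subset(0,\infty)$ such that, at each crossing of $D$, the upper edge has the higher interval. Choose small round disks around the punctures, in which both $D$ and the projection of $N_1$ consist of radii. Put the punctures at height $0$. Outside the disks, let the height along the chain of $e$ run through $I_e$, being constant on each spine and strictly increasing on each segment. Inside the disks, join the punctures to the ends of these lifts by straight segments.

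We claim that $\Gamma$ is spanned. Each spine is a simple arc, so a small isotopy makes the height strictly increasing along each chain. The homotopy in (b) can be performed outside the disks, with the ends sliding on their boundaries. Keeping heights fixed, it lifts to an isotopy. Indeed, each chain remains the graph of a function of the height, different chains lie in different slabs, and the straight segments at a puncture end at different heights. At the end, the graph has the diagram $D$, which proves the claim.

Finally, for each arch, lift $w$ slightly above and $w'$ slightly below the level of its spine. The six triangles form an embedded, nearly horizontal disk. These disks lie at different levels, and by (a) each meets $\Gamma$ only in its spine. Lemma~\ref{lem:band} shows that this lift of $\pi(N_1)$ is spanned.
\end{proof}

Triangulating the spanning surface creates new edges, which must not act as hinges. We lock them with Sch\"onhardt's twisted prism \cite{Sch}. Let $\omega=e^{2\pi i/3}$, and in $\mathbb{C}\times\R$ put
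\[
A_j=(e^{\pi i/6}\omega^j,1),\qquad B_j=(\omega^j,0),\qquad C=(0,1),\qquad j\in\mathbb{Z}/3.
\]
Let $L$ be the embedded sphere with faces $B_0B_1B_2$, $A_jB_jB_{j-1}$, $A_jA_{j-1}B_{j-1}$ and $CA_jA_{j-1}$. It is Sch\"onhardt's polyhedron with its top face subdivided at $C$. The following is an instance of Connelly's energy method \cite{Con82}.

\begin{lemma}\label{lem:prism}
The edges of $L$ other than $A_0A_1$ form a locally rigid framework.
\end{lemma}

\begin{proof}
For any seven points we have
\begin{multline*}
\sum_j\bigl|\sqrt3(A_j-C)-(B_j-B_{j-1})\bigr|^2\\
=\sum_j\Bigl(3|A_j-C|^2+|B_j-B_{j-1}|^2+\sqrt3|A_j-B_j|^2-\sqrt3|A_j-B_{j-1}|^2\Bigr).
\end{multline*}
The right side depends only on the given edge lengths, and the left side vanishes at $L$. So if we fix the bottom triangle, the points $C,A_0,A_1,A_2$ can only move by a common translation. The three vectors $A_j-B_j$ are linearly independent and have fixed lengths. Hence a small translation must be zero.
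\end{proof}

\begin{lemma}\label{lem:lock}
Let $e$ be an edge of an embedded polyhedron $P$. There is an embedded polyhedron $P'$ of the same genus, containing all vertices of $P$ and all its edges except $e$, and an edge $e^*$ of $P'$ off the fixed face, with the following property. If the length of $e^*$ is left free, then forgetting the new vertices is a homeomorphism from the configurations near $P'$ onto those near $P$. It preserves the angles $\alpha_f$ for $f\neq e$, and the length of $e^*$ is a strictly monotone function of $\alpha_e$.
\end{lemma}

\begin{proof}
Erecting a low pyramid on a face does not change the germ of the configuration space, so we may assume that the dihedral angle at $e$ is not $\pi$. Let $a,b$ be the vertices opposite to $e$. Subdivide $e$ at a point $p$, and join $p$ to $a$ and $b$. The vertex equation at $p$ has linearization of rank $3$. Its small solutions therefore form a single smooth curve, namely the one on which $pa$ and $pb$ have angle $0$. So the germ is again unchanged. Subdivide in the same way at a second point $q$ close to $p$. If the fixed face is modified, we fix instead a new face that moves with it and does not contain $pq$.

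Near $pq$, the surface is a dihedral wedge, so it lies strictly on one side of some plane through $e$, apart from $e$ itself. The segment $A_0A_1$ is an edge of the convex hull of $L$. We can thus place a small copy of $L$ on the other side of the plane, with $A_0A_1=pq$ and $L\cap P=pq$. Name the two faces of $L$ at this edge so that $pqa$, $pqa'$, $pqb'$, $pqb$ occur in this order around it.

Fill the gap between $pqa$ and $pqa'$ with a chain of nondegenerate tetrahedra $pqc_ic_{i+1}$, where $c_0=a$, $c_r=a'$ and $r\geq2$. Take the intermediate points in successive half-planes of the gap, close to the midpoint of $pq$. The first and last tetrahedra are then thin caps on the two faces, and the others lie in a thin spindle around $pq$. So the chain meets $P\cup L$ only in these two faces. Fill the gap between $pqb'$ and $pqb$ in the same way. Now delete the edge $pq$ and its four faces, and add the triangles $pc_ic_{i+1}$ and $qc_ic_{i+1}$ of both chains. This replaces a disk of $P$ by another disk, and gives an embedded polyhedron $P'$. Let $e^*$ be one of the edges $c_ic_{i+1}$ of the second chain.

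By Lemma~\ref{lem:prism}, the vertices of $L$ move rigidly. In particular $|p-q|$ is constant, so each nearby configuration restricts to one of $P$, and every tetrahedron not containing $e^*$ is rigid. Conversely, a configuration of $P$ extends uniquely: the first chain ties $L$ to $pqa$, and the two parts of the second chain are tied to $L$ and to $pqb$. The angles around $pq$ add up to $2\pi$. Hence the dihedral angle at $pq$ of the remaining tetrahedron changes by $\pm\alpha_e$, and the length of $e^*$ is strictly monotone in that angle.
\end{proof}

\begin{theorem}\label{thm:embed}
Every network on $S$ is refined by the edge network of an embedded polyhedron homeomorphic to $S$. In particular, for every polyhedron $P$ with distinct vertices there is an embedded polyhedron $P'$ of the same genus, whose vertices include those of $P$, such that forgetting the new vertices is a homeomorphism between neighborhoods of $P'$ in $\Conf(P')$ and of $P$ in $\Conf(P)$.
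\end{theorem}

\begin{proof}
By Proposition~\ref{prop:untangle}, we may assume that the network lies on an embedded copy of $S$. Triangulate this surface so that a subdivision of the network is a subcomplex and $o$ lies inside a face. The motions of the subdivided network are the motions of this polyhedron in which all other edges have angle $0$. Apply Lemma~\ref{lem:lock} to each of these other edges in turn, keeping the length of $e^*$ fixed. This imposes exactly the conditions $\alpha_e=0$, and proves the first statement. The second follows from Example~\ref{ex:polyhedron} and (R1).
\end{proof}

\begin{remark}
The hypotheses cannot be weakened. An embedded closed surface in $\R^3$ is orientable, and its vertices are distinct.
\end{remark}

\section{Tracing}\label{sec:tracing}

From now on $S$ is a sphere. By Theorem~\ref{thm:embed} we can ignore collisions in space, as long as the vertices are distinct. What remains is to keep the drawing on $S$ free of crossings. In Section~\ref{sec:links} we couple arbitrary pairs of hinges, and in Section~\ref{sec:kempe} we deduce the tracing theorems.

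\subsection{Links between hinges}\label{sec:links}

Put $t_e=\tan(\alpha_e/2)$, and let $G$ be the group of real M\"obius maps $t\mapsto at/(1+bt)$ with $a\neq0$. A \emph{link} is a relation $t_f=m(t_e)$ with $m\in G$. We say that a relation can be \emph{imposed} on $N$ if there is a network $N'$ on the sphere, whose vertices include those of $N$, and a homeomorphism from $\M(N')$ onto the motions of $N$ that satisfy the relation. We require (R1), and that each edge $e$ of $N$ has a counterpart in $N'$ with the same angle.

Each modification below takes place in disks of $S$ that avoid $o$ and the old vertices, and it leaves in place the ends of the old edges. Paths from $o$ can avoid these disks, so (R1) is automatic. Since $G$ contains $t\mapsto-t$, we need not keep track of signs.

\begin{lemma}\label{lem:gear}
Let $e$ and $f$ be edges joined by an arc in a face. Suppose that their lines meet at a right angle, at a point that is not a vertex. Then the link $t_f=m(t_e)$ can be imposed for all $m$ in a dense open subset of $G$, changing the drawing only near the arc.
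\end{lemma}

\begin{proof}
Take the two lines as the first two coordinate axes, with unit vectors $n_1,n_2$. Put $w=0$, $u=3n_1$ and $v=6n_2$. For $k\in\R^3\setminus\{0\}$, let $u',v'$ be the mirror images of $u,v$ in the plane $k^\perp$. Let $w'$ be the mirror image of $w$ in the plane through $u,v,u',v'$. The two mirrors are perpendicular, so their product is a half-turn, and we obtain a line-symmetric octahedron $O$.

For $k=(1,1,1)$ we have $u'=(1,-2,-2)$ and $v'=(-4,2,-4)$. No three of $u,v,u',v'$ are collinear, and their plane $2x+y-3z=6$ misses $w$. The line $ww'$ meets this plane at $\frac17(6,3,-9)$, which lies on neither of the lines $uv$ and $uv'$, and hence on neither of their mirror images. So $O$ is nondegenerate. The vertices depend rationally on $k$, so this holds for $k$ in a dense open set.

We now compute the classical relation at the symmetric vertex $w$, which goes back to \cite{Bricard}. Let $\rho$ be the half-turn about $k$. The edges at $w$ lie along $n_1,n_2,\rho n_1,\rho n_2$. Let $R_1,R_2$ be rotations about $n_1,n_2$, with half-angle tangents $s,t$. Then
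\[
R_1R_2(\rho R_1\rho)(\rho R_2\rho)=(R_1R_2\rho)^2.
\]
This is the identity if the quaternion $(1+sn_1)(1+tn_2)k$ has real part zero, that is, if
\begin{equation}\label{eq:gear}
k_1s+k_2t+k_3st=0.
\end{equation}
By Lemma~\ref{lem:octahedron}, equation \eqref{eq:gear} is the relation between the edges $wu$ and $wv$ on $\M(O)$. As $k$ varies, it runs through a dense open subset of $G$.

Shrink $O$ towards $w$ so that its vertices are unused points. Draw it in the middle of the arc, with $uvw$ as its outer face, $wu$ facing $e$, and $wv$ facing $f$. Subdivide $e$ twice, and delete its middle piece and the edge $wu$. Join the two loose ends of $e$ to $w$ and $u$ by two edges that do not cross. Both have the same line as $e$. Do the same with $f$ and $wv$.

The remaining edges of $O$ form a connected graph. By Lemma~\ref{lem:octahedron}, the six vertex equations force the rotations at all six vertices to be those of one motion $\alpha(\tau)$. In particular, the two loose ends of $e$ receive mutually inverse rotations, exactly as if the middle piece were present. The same holds for $f$. The only new condition on the old angles is \eqref{eq:gear}, up to signs.
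\end{proof}

\begin{lemma}\label{lem:short}
If two edges are joined by an arc in a face, then any link between them can be imposed, changing the drawing only near the arc.
\end{lemma}

\begin{proof}
Let $L_0$ and $L_5$ be their lines. Choose a general line $L_1$ meeting $L_0$ at a right angle, and likewise $L_2$ for $L_1$, and $L_4$ for $L_5$. Let $L_3$ be the common perpendicular of $L_2$ and $L_4$. The five meeting points are distinct and unused. Along the arc, draw four bigons with lines $L_1,\ldots,L_4$, whose vertices avoid these points. Apply Lemma~\ref{lem:gear} to the five pieces of the arc. This imposes a product of five elements of $G$, each chosen freely in a dense open set. Every element of $G$ is such a product, because $mU^{-1}$ meets $U'$ for any $m\in G$ and any dense open sets $U,U'$.
\end{proof}

\begin{proposition}\label{prop:link}
Any link between any two edges of a network on the sphere can be imposed.
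\end{proposition}

\begin{proof}
Join the two edges $e$ and $f$ by a simple arc transverse to the graph. We must carry an angle across each edge $c$ that the arc meets, without constraining $c$.

Draw $c$ horizontally and the arc vertically. Replace a piece of $c$ by two parallel edges, an upper and a lower one. Then replace the right half of each of them by two parallel edges. Place all new vertices on the line of $c$, and orient all edges from left to right. By Example~\ref{ex:flow}, the flows are, from top to bottom,
\[
a,\ b\quad\text{on the left},\qquad x,\ a-x,\ b-y,\ y\quad\text{on the right},
\]
where $a+b$ is the flow of $c$. The central face is bounded by the edges with flows $a$, $a-x$, $b-y$ and $b$. Using two disjoint arcs in this face, impose $a=b$ and $a-x=b-y$ by Lemma~\ref{lem:short}. Then $a$ and $b$ are both half the flow of $c$, and the only new freedom is the common value $x=y$.

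Insert such a piece at every crossing. The remaining parts of the arc lie in faces, and we let them end on the edges with flows $x$ and $y$. By Lemma~\ref{lem:short}, we can set each value $x$ equal to the preceding one, starting with $\alpha_e$, and impose the given link along the last part. All new angles are continuous functions of the old ones.
\end{proof}

\begin{proposition}\label{prop:polynomial}
Let $F$ be a real polynomial in the variables $t_e$ with $F(0)=0$. Then the equation $F=0$ can be imposed.
\end{proposition}

\begin{proof}
Identify $\R\cup\{\infty\}$ with the circle by $t=\tan(\theta/2)$, and write $\oplus$ for addition of angles. An auxiliary variable near a base value $\theta_0$ is represented by a new bigon with angle $\theta-\theta_0$. By Proposition~\ref{prop:link} and Example~\ref{ex:flow}, we can impose the following relations whenever the base values satisfy them:
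\begin{itemize}
\item $x$ is constant, by a link to an isolated edge;
\item $z=x\oplus y$, by three links to a theta graph;
\item $y=M(x)$ for a fixed $M\in\mathrm{PGL}_2(\R)$, which is a link once both base values are rotated to $0$.
\end{itemize}
Let $T_a(t)=t\oplus a$. The conjugates of the generator of this one-parameter group span the simple Lie algebra $\mathfrak{sl}_2(\R)$. Hence there are $C_1,C_2,C_3\in\mathrm{PGL}_2(\R)$ such that
\[
(a,b,c)\longmapsto M=C_1T_aC_1^{-1}\,C_2T_bC_2^{-1}\,C_3T_cC_3^{-1}
\]
is a chart at the identity. For this variable map $M$, the relation $z=M(x)$ is a chain of relations from the list.

For $y$ near $0$, the conditions $M(\infty)=\infty$, $M(0)=y$, $M(1)=y+1$ determine $(a,b,c)$ and give $M(x)=x+y$. For $y$ near $1$, the conditions $M(\infty)=\infty$, $M(0)=0$, $M(1)=y$ give $M(x)=xy$. An arbitrary real base value $y_0$ is handled by
\[
x+y=\bigl(x+(y-y_0)\bigr)+y_0,\qquad xy=x(y-y_0+1)+(y_0-1)x.
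\]
We can therefore compute $F$ one operation at a time, and set the result equal to $0$. Every auxiliary variable is a uniquely determined continuous function of the $t_e$.
\end{proof}

\subsection{Kempe's theorem for spheres}\label{sec:kempe}

\begin{theorem}\label{thm:local}
Let $V\subset\R^n$ be a real algebraic set containing $0$. Let $f_1,\ldots,f_k:\R^n\to\R^3$ be polynomial maps such that the points $f_i(0)$ are distinct. There are an embedded polyhedral sphere $P$, vertices $p_1,\ldots,p_k$, and a homeomorphism $x\mapsto P_x$ from a neighborhood of $0$ in $V$ onto a neighborhood of $P=P_0$ in $\Conf(P)$, such that in $P_x$ each vertex $p_i$ is at $f_i(x)$. Moreover, for each $j$, some dihedral angle of $P_x$ is a strictly monotone function of $x_j$.
\end{theorem}

\begin{proof}
Start with $n$ bigons, and let $x_j$ be the variable $t_e$ of an edge of the $j$th one. For each $i$, draw three nested bigons in the face of $o$. Inside the innermost one, draw an isolated edge with one end $p_i$ placed at $f_i(0)$. This network has $n+3k$ free angles. The position of $p_i$ is $R_{i1}R_{i2}R_{i3}f_i(0)$, where the $R_{ij}$ are rotations about the lines of the three bigons. Choose these lines so that the three rotations move $f_i(0)$ in linearly independent directions. By the inverse function theorem, the equations
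\begin{equation}\label{eq:arm}
R_{i1}R_{i2}R_{i3}f_i(0)=f_i(x)
\end{equation}
then determine the $3k$ angles as continuous functions of $x$ near $0$. After clearing the denominators $1+t_e^2$, these equations are polynomial. Impose them, together with the equations of $V$, by Proposition~\ref{prop:polynomial}. The statement follows from Theorem~\ref{thm:embed}, using (R1) and (R2).
\end{proof}

\begin{example}
Let $V$ be the curve $(x+1)^d+y^d=1$, and let $f_1(x,y)=(x,y,0)$. We obtain an embedded sphere with a one-parameter flex in which a vertex draws an arc of the Fermat curve. The Zariski closure of this flex contains a curve that dominates $V$, and whose genus is therefore at least $(d-1)(d-2)/2$. In contrast, the one-parameter flexes surveyed in \cite[Section 2]{Gai} are all rational or elliptic.
\end{example}

As a polyhedron runs through a connected component of its configuration space, each vertex traces a compact connected semialgebraic set. Our last result says that there is no other restriction, even for spheres that never touch themselves.

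\begin{theorem}\label{thm:kempe}
Let $X\subset\R^3$ be a nonempty compact connected semialgebraic set. There are a polyhedral sphere $P$ and a vertex $p$ such that the connected component of $P$ in $\Conf(P)$ consists of embedded polyhedra, and the set of positions of $p$ on this component is $X$.
\end{theorem}

\begin{proof}
We first write $X$ as a projection of a compact connected algebraic set. By the finiteness theorem \cite[Theorem 2.7.2]{BCR} and distributivity, $X=\bigcap_i\bigcup_j\{g_{ij}\geq0\}$ for finitely many polynomials $g_{ij}$. The set
\[
Z=\Bigl\{(x,\lambda):\ \lambda_{ij}\geq0,\ \sum_j\lambda_{ij}=1,\ \sum_j\lambda_{ij}g_{ij}(x)\geq0\ \text{ for all }i,j\Bigr\}
\]
is compact and projects onto $X$ with convex fibers. Replace each inequality $h\geq0$ by an equation $h=a^2+b^2$ in two new variables. This gives a compact algebraic set $Y\subset\R^n$ that projects onto $Z$, with fibers that are products of circles and points. Both projections are closed maps with connected fibers, so $Y$ is connected. Its first three coordinates map it onto $X$.

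Write $Y=\{F=0\}$, where $F$ has degree $d\geq1$. Let $V\subset\R^n\times\R$ be defined by the homogenization $s^dF(y/s)$. Its slice at $s=\varepsilon>0$ is $\varepsilon Y\times\{\varepsilon\}$. Apply Theorem~\ref{thm:local} to $V$ and the map $f_1(y,s)=(y_1,y_2,y_3)$. Then apply Lemma~\ref{lem:lock} to an edge whose angle is strictly monotone in $s$. With the length of $e^*$ left free, we obtain an open set $U$ of embedded configurations, which is homeomorphic to a neighborhood $W$ of $0$ in $V$. On $U$, the length of $e^*$ is a strictly monotone function of $s$.

Choose $\varepsilon$ so small that the whole slice at $s=\varepsilon$ lies in $W$, and give $e^*$ the corresponding length. The configurations in $U$ with this length form an open subset of the resulting configuration space. This subset is homeomorphic to $Y$, so it is compact and connected, and hence it is a connected component. On it, the vertex $p=p_1$ traces exactly $\varepsilon X$. Scaling by $1/\varepsilon$ completes the proof.
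\end{proof}

\begin{remark}
Theorems~\ref{thm:embed} and~\ref{thm:local} concern small flexes, and in Theorem~\ref{thm:kempe} the sphere may be much larger than $X$. We do not know whether self-intersections can be removed along an entire prescribed flex during which the vertices stay distinct.
\end{remark}

\end{document}
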